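# Largest two-distance sets in almost all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M(d)$ be the largest size of a two-distance set in $\mathbb R^d$. Its value was known only for $d\le 22$. We prove that $M(d)=\binom{d+1}2$ for all but $O(x^{9/10})$ dimensions $d\le x$, and that in these dimensions the edge midpoints of a regular simplex form the only extremal set. We also prove $M(d)\le\binom{d+1}2+O(1)$ unless $d$ is within a bounded distance of an odd square, and we find the asymptotic maximum for each fixed Larman–Rogers–Seidel ratio. As a consequence, Erdős's problem on isosceles sets is solved in almost all dimensions.

## 1. Introduction

A finite set in $\mathbb R^d$ is a *two-distance set* if exactly two distances occur between its distinct points. For $d\ge3$,
$$\binom{d+1}2\le M(d)\le\binom{d+2}2 .$$
The lower bound comes from the Johnson configuration $J(d+1,2)$, the set of edge midpoints of a regular simplex. The upper bound is due to Bannai, Bannai and Stanton [2] and to Blokhuis [3].

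Lisoněk [10] completed the determination of $M(d)$ for $d\le8$. Bu, Lee, Sheng, Tsai, Yi and Yu [4] recently determined it for $9\le d\le22$. In the next dimension one knows $277\le M(23)\le299$ [6, 13]. To our knowledge, no value with $d\ge23$ was known, and the gap between the bounds was linear in $d$ in every large dimension.

More is known for sets on a sphere. Extending work of Musin [11], Glazyrin and Yu [7] proved that the spherical maximum is $\binom{d+1}2$ whenever $d\ge7$ and $d+3$ is not an odd square.

We solve the unrestricted problem, with uniqueness, for a set of dimensions of density one.

**Theorem 1.** *There is a set $\mathcal E$ of positive integers with $|\mathcal E\cap[1,x]|=O(x^{9/10})$ such that, for every $d\notin\mathcal E$,*
$$M(d)=\binom{d+1}2,$$
*and every two-distance set of this size in $\mathbb R^d$ is similar to $J(d+1,2)$.*

*For a suitable absolute constant $C$, one may take $\mathcal E$ to consist of those $d$ for which there is an odd $\gamma\ge1$ such that either*

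1. $|d-\gamma^2|\le C\gamma^{4/5}$, *or*
2. $\left|d-\dfrac{(m\gamma-4)^2}{m^2-4}\right|\le C\left(\gamma^{1/5}+\dfrac{\gamma^{1/2}}m\right)$ *for some integer $m$ with* $3\le m\le C\gamma^{3/5}$.

Outside a smaller exceptional set, with $O(\sqrt x)$ elements up to $x$, we determine $M(d)$ up to an additive constant.

**Theorem 2.** *There is an absolute constant $C$ such that $M(d)\le\binom{d+1}2+C$ whenever $|d-\gamma^2|>C$ for every odd $\gamma$.*

Let $M_\kappa(d)$ be the maximum size when the squared distances have ratio $(\kappa-1):\kappa$. The case $\kappa=2$ is solved exactly in [4].

**Theorem 3.** *For each fixed integer $\kappa\ge2$, we have $M_\kappa(d)=(1+o(1))\,\dfrac{d^2}{\kappa(\kappa-1)}$ as $d\to\infty$.*

A problem going back to Erdős (1946) asks for the largest size $\operatorname{iso}(d)$ of a subset of $\mathbb R^d$ in which every three points form an isosceles triangle. The answer was known for $d\le22$. Yi [13, Corollary 1.5] proved that $\operatorname{iso}(d)=\max\{M(d),\binom{d+1}2+1\}$ if $d\ge8$ and neither $d+2$ nor $d+3$ is an odd square. Theorem 1 therefore gives the following.

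**Corollary 4.** *For every $d\notin\mathcal E$, we have $\operatorname{iso}(d)=\binom{d+1}2+1$.*

The constants are effective, but we have not computed them, so we settle no particular small dimension. Removing all large exceptions near odd squares would require excluding tight spherical 4-designs in dimensions $\gamma^2-3$, which is a long-standing open problem.

**Quoted results.** Besides Ramsey's theorem and the bound $M(d)\le\binom{d+2}2$, the proofs of the theorems use the following.

* (Larman–Rogers–Seidel [9].) If a two-distance set in $\mathbb R^d$ has more than $2d+3$ points, its squared distances have ratio $(\kappa-1):\kappa$ for an integer $\kappa\ge2$ with $2\kappa-1\le\sqrt{2d}$.
* ([4, Theorem 1.1].) For $d\ge10$ we have $M_2(d)=\binom{d+1}2$, attained only by sets similar to $J(d+1,2)$.
* (Wilson [12].) For fixed $\kappa$, a Steiner system $S(2,\kappa,v)$ exists for all large $v\equiv1\pmod{\kappa(\kappa-1)}$.

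**Method.** Section 2 treats bounded $\kappa$. It uses quasi-cliques, an idea of Hoffman developed in [8], and projection onto large cliques as in [1].

For large $\kappa$, we show that a set with at least $\binom{d+1}2$ points is nearly isotropic, and that its fourth moment is nearly determined by a weighted third moment. The latter is an approximate version of the Norton algebra of a strongly regular graph [5]. The symmetry of the fourth moment then attaches to many points matrices that are almost projections and almost commute. The trace of a product of two commuting projections is an integer, and this forces a Diophantine relation between $d$ and $\kappa$.

**Notation.** We write $|\cdot|$ for the norm on $\mathbb R^d$. We write $\|\cdot\|$ for the Euclidean norm on $\mathbb R^N$ and for the Hilbert–Schmidt norm of matrices and linear maps. The operator norm is $\|\cdot\|_{\rm op}$. For matrices and maps, $Y=Y'+O(r)$ means $\|Y-Y'\|=O(r)$.

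## 2. A fixed ratio: proof of Theorem 3

The incidence vectors of the blocks of an $S(2,\kappa,v)$ with $d-O(1)\le v\le d$ give the lower bound.

For the upper bound, let $X\subset\mathbb R^d$ have $N$ points and squared distances $2\kappa-2$ and $2\kappa$. We may assume that $N/d$ is large. Join two points if they are at the shorter distance, and let $A$ be the adjacency matrix.

For any points $y_i\in\mathbb R^d$ and any $\alpha$, the matrix $(\alpha-\frac12|y_i-y_j|^2)$ has rank at most $d+2$. In particular $\operatorname{rank}(\kappa I+A)\le d+2$. For a symmetric matrix $\Xi$ we shall use
$$(\operatorname{tr}\Xi)^2\le\operatorname{rank}(\Xi)\,\|\Xi\|^2.\tag{1}$$

Fix an integer $t$ that is large in terms of $\kappa$. Write $p\approx q$ if $|p-q|\le C_\kappa/t$, with $C_\kappa$ independent of $t$. In this section, constants in $O(\cdot)$ may depend on $\kappa$ and $t$.

**Simplices.** Let $Y$ be a clique or an independent set with $n\ge t$ points, centroid $c$ and squared edge length $2a$. Since $Y$ is a regular simplex,
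$$\sum_{y\in Y}\langle v,y-c\rangle^2\le a|v|^2,\qquad |x-c|^2=\frac1n\sum_{y\in Y}|x-y|^2-a\Big(1-\frac1n\Big).\tag{2}$$
Suppose $x\in X\setminus Y$ has $j$ neighbours in $Y$. The numbers $\langle x-c,y-c\rangle$ have mean zero, and their values on neighbours and non-neighbours differ by $1$. Hence $j(n-j)/n\le2\kappa^2$, so $\min(j,n-j)\le4\kappa^2$. It follows that, for every $x\in X$,

* $|x-c|^2\approx\kappa-1$ or $\kappa+1$ if $Y$ is a clique;
* $|x-c|^2\approx\kappa$ or $\kappa-2$ if $Y$ is independent.

For a clique $Y$ put $Q(Y)=\{x\in X:|x-c|^2<\kappa\}$. This set contains $Y$ and all common neighbours of $Y$. A point outside it has at most $4\kappa^2$ neighbours in $Y$.

For distinct $x,y\in Q(Y)$ we have $\langle x-c,y-c\rangle\approx0$ if they are adjacent, and $\approx-1$ otherwise. If $x\in Q(Y)$ had $r=(\kappa-1)^2+1$ non-neighbours in $Q(Y)$, Cauchy–Schwarz would give $r^2\le r(\kappa-1)^2+C_\kappa/t$, which is false. So every $n'$-point subset of $Q(Y)$ contains a clique of size at least $n'/\kappa^2$. In particular $|Q(Y)|\le\kappa^2(d+1)$.

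**Choice of origin.** We claim that $X$ has an independent set of size $t$. Otherwise Ramsey's theorem and $|Q(Y)|=O(d)$ give cliques $Y_1,\dots,Y_t$ of size $4\kappa^2t+1$ with $Y_j\cap Q(Y_i)=\emptyset$ for $i<j$. Choosing one point greedily from each of $Y_t,\dots,Y_1$ in turn gives such an independent set after all.

Place its centroid at the origin. Points with $|x|^2\approx\kappa-2$ have mutual inner products $\approx-1$ or $-2$. There are fewer than $\kappa$ of them, since the sum of $\kappa$ of them would have negative squared norm. Delete them. The Gram matrix of $X$ is now entrywise $\approx\kappa I+A$.

**Quasi-cliques.** Call $Q(Y)$ a *quasi-clique* when $Y$ is a $t$-clique. The centroid $c$ of $Y$ satisfies $|c|^2\approx1$. Also $\langle x,c\rangle\approx1$ for $x\in Q(Y)$, and $\langle x,c\rangle\approx0$ for the other points of $X$.

Let $Y'$ be another $t$-clique, with centroid $c'$, and put $j=|Y'\cap Q(Y)|$. Applying (2) to $Y'$ with $v=c$ gives $j(t-j)/t\le8\kappa$. Thus $\langle c,c'\rangle\approx j/t\approx0$ or $1$. In the second case $|c-c'|^2\approx0$, so $Q(Y')=Q(Y)$.

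Hence distinct quasi-cliques have nearly orthonormal centroids $c$, and every $t$-clique inside a quasi-clique generates it. This has four consequences.

**(Q1)** Each point lies in at most $\kappa$ quasi-cliques, because $|x|^2\approx\kappa$.

**(Q2)** Distinct quasi-cliques share no $t$-clique, so they share $O(1)$ points. A point outside a quasi-clique has fewer than $t$ neighbours in any clique inside it.

**(Q3)** All but $O(1)$ neighbours of $x$ share a quasi-clique with $x$. Indeed, the remaining neighbours contain no $t$-clique, and by Cauchy–Schwarz they contain no independent set of size $\kappa^2+1$.

**(Q4)** If $x$ lies in $\kappa$ quasi-cliques, no other point lies in two of them. Indeed, $|x-\sum c_i|^2\approx0$ for the corresponding centroids, so such a point would have inner product at least $3/2$ with $x$.

**Counting.** Fix $\epsilon>0$ and let $d\to\infty$. Call a quasi-clique *large* if it has at least $\epsilon d$ points, and let $n$ be the number of large ones. Choose in each a clique of size $k=\lceil\epsilon d/\kappa^2\rceil$, with centroid $\hat c_i$.

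By (Q2), all but $O(k)$ pairs between two of these cliques are at squared distance $2\kappa$. Hence $|\hat c_i-\hat c_j|^2=2+O(1/k)$ for $i\ne j$. Applying (1) to $(1-\frac12|\hat c_i-\hat c_j|^2)$ gives $n^2\le(d+2)(n+O(n^2/k^2))$. Thus $n\le d+O_\epsilon(1)$.

Let $V$ be the incidence matrix of points against large quasi-cliques, and put $\Xi=\kappa I+A-VV^T$. This matrix has rank $O(d)$ and bounded entries. By (Q1)–(Q3) and the bound on non-neighbours within a quasi-clique, each row has $O(\epsilon d)$ nonzero entries. So (1) gives $\operatorname{tr}\Xi=O(\sqrt\epsilon\,d^2)$.

The diagonal entries of $\Xi$ are nonnegative integers. Hence all but $O(\sqrt\epsilon\,d^2)$ points lie in exactly $\kappa$ large quasi-cliques. By (Q4), there are at most $\binom n2/\binom\kappa2$ such points. Letting $\epsilon\to0$ proves the theorem. ∎

## 3. Large ratios: the setting

From now on, the constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute. They do not depend on the constant $C_0$ below, which is chosen sufficiently large.

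**Proposition 5.** *Let $X\subset\mathbb R^d$ have $N\ge\binom{d+1}2$ points and squared distances $2\gamma\pm2$, where $C_0\le\gamma\le\sqrt{2d}$. Put $\delta=d-\gamma^2$. Then $\delta\ge-C_0$. If $\delta\ge C_0$, then:*

*(a) $N\le\binom{d+1}2+O(1)$;*

*(b) there is an integer $m\ge3$ with $m\asymp\sqrt{d/\delta}$ and*
$$\left|\Big(1-\frac4{m^2}\Big)d-\Big(\gamma-\frac4m\Big)^2\right|\lesssim1+\frac{\sqrt d}{\delta}+\frac{\sqrt\gamma}{m^{3/2}}.$$

The proof occupies Sections 3–6. Note that $N=d^2/2+O(d)$. Put $g=\gamma^2-1$.

Translate $X=\{x_1,\dots,x_N\}$ so that $\sum x_i=0$, and let $G$ be its Gram matrix. Define $s\in\mathbb R$ and $\xi\in\mathbb R^N$ by
$$|x_i|^2=\gamma+s-2\xi_i,\qquad\sum_i\xi_i=0.$$
As in [4], consider $B_{ij}=\gamma-\frac12|x_i-x_j|^2$. Then
$$B_{ij}=G_{ij}-s+\xi_i+\xi_j,\qquad B_{ii}=\gamma,\qquad B_{ij}=\pm1\quad(i\ne j).\tag{3}$$
The mean of row $i$ is $\xi_i-s$. Hence $s=O(1)$, $\xi_i=O(1)$, $|x_i|^2=\gamma+O(1)$ and $\|G\|\lesssim N$.

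Let $F=\sum_ix_ix_i^T$. Choose an orthonormal eigenbasis $e_1,\dots,e_d$ of $F$, with eigenvalues $\lambda_1,\dots,\lambda_d$. Put
$$\lambda=\frac{\operatorname{tr}F}d=\frac{N(\gamma+s)}d,\qquad F_0=F-\lambda I,\qquad\sigma=\frac{\|F_0\|}\lambda.$$
Thus $\lambda\asymp\gamma d$ and $\lambda^2/N\asymp g$.

For $u\in\mathbb R^d$ let $\ell_u=(\langle x_i,u\rangle)_i\in\mathbb R^N$, and write $\ell_a=\ell_{e_a}$. Then $\langle\ell_u,\ell_v\rangle=\langle Fu,v\rangle$ and $G\ell_u=\ell_{Fu}$. Products of vectors in $\mathbb R^N$ are taken entrywise.

Let $\mathcal S$ be the space of symmetric $d\times d$ matrices, and write $u\odot v=\frac12(uv^T+vu^T)$. Let $P$ be the orthogonal projection of $\mathbb R^N$ onto $\mathbf 1^\perp$. Define
$$\Phi:\mathcal S\to\mathbb R^N,\quad\Phi A=P(x_i^TAx_i)_i,\qquad H=\Phi\Phi^*,$$
$$D=\operatorname{diag}(\xi),\qquad S=\Phi^*\xi=\sum_i\xi_ix_ix_i^T.$$
We have $H=P(G_{ij}^2)P$. Squaring (3) entrywise gives the basic identity
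$$H=gP+2sG-2P(DG+GD)P-2\xi\xi^T.\tag{4}$$
In particular,
$$0\le\|\Phi^*\ell_u\|^2\le g\langle Fu,u\rangle+2s|Fu|^2-4\langle Su,Fu\rangle.\tag{5}$$
Also $|\langle Su,v\rangle|\lesssim\|\ell_u\|\|\ell_v\|$, since $\xi_i=O(1)$.

## 4. The set is nearly isotropic and nearly spherical

**Lemma 6.** *Every $\lambda_a$ is at most $2\lambda$, all but $O(1)$ of them are at least $\lambda/2$, and $\sigma\lesssim\sqrt d/\gamma$.*

*Proof.* Put $T_{abc}=\langle\ell_a\ell_b,\ell_c\rangle$. By (5),
$$\sum_{b,c}T_{abc}^2=\|\Phi^*\ell_a\|^2\le g\lambda_a+O(\lambda_a^2).\tag{6}$$

Let $\Pi$ be the projection onto the orthogonal complement of $\mathbf 1,\ell_1,\dots,\ell_d$. By (4), $\Pi H\Pi=g\Pi-2(\Pi\xi)(\Pi\xi)^T$. Its eigenvalues lie in $[0,g]$, and at least $N-d-2$ of them equal $g$. Since $N\ge\dim\mathcal S$, it follows that
$$\Phi^*\Pi\Phi=g(\mathrm{Id}-Q),\qquad Q\succeq0,\qquad\operatorname{tr}Q\le d+2.\tag{7}$$
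Put $q_a=\sum_b\langle Q(e_a\odot e_b),e_a\odot e_b\rangle$. Then $q_a\ge0$ and $\sum q_a\le d+2$.

Decomposing each $\ell_a\ell_b$ along $\mathbf 1$, the $\ell_c$ and the range of $\Pi$ gives
$$(\gamma+O(1))\lambda_a=\sum_b\|\ell_a\ell_b\|^2=\frac{g(d+1)}2-gq_a+\frac{\lambda_a^2}N+\sum_{b,c}\frac{T_{abc}^2}{\lambda_c}.\tag{8}$$
Terms with $\lambda_c=0$ are omitted. Since $g(d+1)/2=(\gamma+O(1))\lambda$, we obtain
$$\lambda_a\ge\lambda\big(1-O(1/\gamma+q_a/d)\big).\tag{9}$$

Call an index $c$ *small* if $\lambda_c<\lambda/2$, *large* if $\lambda_c>2\lambda$, and *middle* otherwise. By (9) there are $O(1)$ small indices. By (6), each satisfies $\sum_{a,b}T_{abc}^2/\lambda_c\lesssim\lambda$. Hence (6) and (8) give
$$\gamma\lambda_a\le\gamma\lambda+O(\lambda+\lambda_a^2/\lambda).\tag{10}$$

Suppose a large index exists. Let $\mu=\lambda_1$ be the least eigenvalue exceeding $2\lambda$, and put $f=\ell_1$. Write
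$$f\ell_a=\ell_{Le_a}+r_a,$$
where $L_{ca}=T_{1ac}/\lambda_c$ for middle $c$, and $L_{ca}=0$ otherwise.

The vector $r_a$ has components in the range of $\Pi$, along $\mathbf 1$, along the small $\ell_c$ and along the large $\ell_c$. Estimating these in turn, and using $\mu\le\|G\|\lesssim N$, we get
$$\sum_a\|r_a\|^2\lesssim gd+\frac{\mu^2}N+\lambda+\frac{g\mu+\mu^2}\mu\lesssim\gamma\lambda+\mu.\tag{11}$$
Moreover $\|L\|_{\rm op}\lesssim1$. Indeed, $L^Tv=(\Phi^*\ell_u)e_1$ with $u=\sum_{c\text{ middle}}v_ce_c/\lambda_c$, and (5) gives $\|\Phi^*\ell_u\|\lesssim\lambda|u|\lesssim|v|$.

Put $\theta=\operatorname{tr}L/d$, $L_0=L-\theta I$ and $A_{ab}=Le_a\odot e_b-Le_b\odot e_a$. Direct expansion gives
$$\sum_{a,b}\|A_{ab}\|^2=d\|L\|^2-(\operatorname{tr}L)^2=d\|L_0\|^2,\qquad\Phi A_{ab}=P(r_b\ell_a-r_a\ell_b).$$
The map $e_ae_b^T\mapsto A_{ab}$ has operator norm $O(1)$, so $\sum\langle QA_{ab},A_{ab}\rangle\lesssim d$. Now (7), (11) and $|x_i|^2\lesssim\gamma$ give $gd\|L_0\|^2\lesssim gd+\gamma(\gamma\lambda+\mu)$. That is,
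$$\lambda\|L_0\|^2\lesssim\gamma\lambda+\mu.$$

Take squared norms in $(f-\theta\mathbf 1)\ell_a=\ell_{L_0e_a}+r_a$ and sum over $a$. We have $f\perp\mathbf 1$, so the left side gives $(\gamma+O(1))(\mu+\theta^2N)$. For large $c$, row $c$ of $L_0$ is $-\theta e_c^T$. Also, by (9),
$$\sum_{c\text{ large}}\lambda_c\le2\sum_c(\lambda_c-\lambda)_+=2\sum_c(\lambda-\lambda_c)_+\lesssim N.$$
Therefore
$$\gamma(\mu+\theta^2N)\lesssim\lambda\|L_0\|^2+\theta^2N+\sum_a\|r_a\|^2\lesssim\gamma\lambda+\mu+\theta^2N.$$
As $\gamma$ is large, this gives $\mu\lesssim\lambda$. Then (10) gives $\mu\le\lambda(1+O(1/\gamma))<2\lambda$, a contradiction.

So no index is large, and (9) and (10) give $|\lambda_a/\lambda-1|\lesssim1/\gamma+q_a/d$. Summing squares yields $\sigma^2\lesssim d/\gamma^2+1\lesssim d/\gamma^2$. ∎

Put
$$w=\sum_i\xi_ix_i,\qquad t=s+\frac\lambda N,\qquad g_1=(1+\sigma)g\lesssim\gamma\sqrt d.$$
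By (3), the equation $\sum_jB_{ij}^2=N+g$ reads
$$x_i^TFx_i+2\langle w,x_i\rangle+\|\xi\|^2+N(\xi_i-s)^2=N+g.\tag{12}$$
Apply $P$ and use $\Phi I=-2\xi$. This gives
$$P\xi^2=2t\xi-\frac1N(\Phi F_0+2\ell_w).\tag{13}$$

**Lemma 7.** *Let $K=(g^2+\|S\|^2+\|\xi\|^4+|s||w|^2)^{1/2}$. Then*
$$K\lesssim g_1,\qquad|w|^2\lesssim\lambda K,\qquad\|\Phi^*\ell_w\|\lesssim\lambda K,$$
*and*
$$d(s+\gamma/d)^2=\delta+O(1).\tag{14}$$
*In particular $\delta\ge-C_0$. If $\delta\ge C_0$, then $s>0$ and $s\asymp\sqrt{\delta/d}$.*

*Proof.* Lemma 6 gives $|w|^2\le2\lambda\|\xi\|^2\le2\lambda K$. Then (5) gives
$$\|\Phi^*\ell_w\|^2\lesssim\lambda(K+|s|\lambda)|w|^2\lesssim\lambda^2K^2.$$
Some index $a$ has both $\lambda_a\ge\lambda/2$ and $|S_{aa}|\le2K/\sqrt d$. Taking $u=e_a$ in (5) shows that
$$s\lambda\ge-O(g+K/\sqrt d).\tag{15}$$

By (4) and $G\xi=\ell_w$,
$$\|S\|^2=\xi^TH\xi=g\|\xi\|^2+2s|w|^2-4\langle\xi^2,\ell_w\rangle-2\|\xi\|^4.$$
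Substituting (13) and $\langle\xi,\ell_w\rangle=|w|^2$ gives
$$\|S\|^2+2\|\xi\|^4+6s|w|^2=g\|\xi\|^2+\frac4N\langle F_0,\Phi^*\ell_w\rangle+\frac8N\langle F_0w,w\rangle.$$
The right side is $O(g_1K)$. If $s<0$, then (15) gives $|s||w|^2\lesssim gK+K^2/\sqrt d$. For either sign of $s$ we obtain $K^2\lesssim g_1K+K^2/\sqrt d$, so $K\lesssim g_1$.

Now average (12) over $i$ and multiply by $d/N$. Since $\|F\|^2=\lambda^2(d+\sigma^2)$, we get
$$(\gamma+s)^2\Big(1+\frac{\sigma^2}d\Big)+\frac{2d\|\xi\|^2}N+ds^2=d+\frac{gd}N.$$
This gives (14), because $\sigma^2\lesssim d/\gamma^2$ and $\|\xi\|^2\lesssim d$.

If $s\le0$, then (15) gives $|s|\lesssim\gamma/d$, and so $\delta=O(1)$. The last assertion now follows from (14). ∎

From now on assume $\delta\ge C_0$, and put $\beta=g+2s\lambda$. We use the following relations repeatedly:
$$s\asymp\sqrt{\delta/d},\qquad\beta\asymp s\lambda\asymp\gamma\sqrt{d\delta},\qquad s\beta\asymp\gamma\delta,$$
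$$\frac\lambda N\lesssim\frac s{\sqrt\delta},\qquad g_1\lesssim\frac\lambda{\sqrt d}\lesssim\beta\lesssim\lambda,\qquad\gamma s\gtrsim1.$$

## 5. The third and fourth moments

Put
$$\tau_i=\sqrt{2/s}\,(s-\xi_i),\qquad z=\sqrt{2/s}\;w/N,\qquad S_2=\sum_i\xi_i^2x_ix_i^T.$$
Define $Z:\mathbb R^d\to\mathbb R^N$ by $Zu=P(\tau\ell_u)$, so that $(Zu)_i=\langle\tau_ix_i+z,u\rangle$. Identity (4) becomes
$$H=gI+ZZ^T-E,\qquad E=\frac gN\mathbf 1\mathbf 1^T+2\xi\xi^T+\frac2sPDGDP.\tag{16}$$

Define $\mathcal T:\mathbb R^d\to\mathcal S$, written $u\mapsto\mathcal T_u$, by
$$\mathcal T_u=\Phi^*Zu+2z\odot Fu=\sum_i\tau_i\langle x_i,u\rangle x_ix_i^T+\langle z,u\rangle F+2z\odot Fu.$$
The trilinear form $\langle\mathcal T_uv,v'\rangle$ is fully symmetric. Finally put
$$\rho_0=g_1\sqrt{d/\delta},\qquad\rho_1=\rho_0+\sigma\lambda.$$

**Lemma 8.** *The matrix $\frac2sS_2$ is the sum of a symmetric matrix of operator norm $O(g_1/\sqrt\delta)$ and one of Hilbert–Schmidt norm $O(g_1)$. Moreover,*
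$$\|H\|_{\rm op},\ \|Z\|_{\rm op}^2,\ \|\mathcal T\|_{\rm op}\lesssim\beta,\qquad\|E\|,\ \|\mathcal T-\Phi^*Z\|\lesssim\rho_0,\qquad\lambda|z|\lesssim g_1/\sqrt\delta,$$
$$Z^TZ=2s\lambda I+O(\rho_1),\qquad\mathcal T^*\mathcal T=2s\lambda\beta I+O(\beta\rho_1).$$

*Proof.* We have $S_2=\|\xi\|^2F/N+\Phi^*\xi^2$. The first summand has operator norm $O(sg_1/\sqrt\delta)$. By (13) and Lemma 7,
$$\|\Phi^*\xi^2\|\lesssim sg_1+\|H\|_{\rm op}\,\sigma\gamma/d.\tag{17}$$
So $\|S_2\|_{\rm op}\lesssim sg_1+\|H\|_{\rm op}/\sqrt d$. Since $\|DG\|_{\rm op}^2\le2\lambda\|S_2\|_{\rm op}$, identity (4) gives
$$\|H\|_{\rm op}^2\lesssim\beta^2+\lambda\|S_2\|_{\rm op}\lesssim\beta^2+\beta\|H\|_{\rm op}.$$
Thus $\|H\|_{\rm op}\lesssim\beta$. Now (17) gives $\|\Phi^*\xi^2\|\lesssim sg_1$, which proves the first assertion.

The matrices $DGD$ and $S_2$ have the same nonzero eigenvalues. Hence $\|E\|\lesssim\rho_0$ and $\|E\|_{\rm op}\lesssim g_1$. By (16), $\|Z\|_{\rm op}^2\lesssim\beta$.

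Next, $|z|\lesssim K/(sN)$, so $\lambda|z|\lesssim g_1/\sqrt\delta$. This bounds the operator norm of $\mathcal T-\Phi^*Z$, a map of rank at most $d$. The stated bounds on $\|\mathcal T-\Phi^*Z\|$ and $\|\mathcal T\|_{\rm op}$ follow.

Finally,
$$Z^TZ=2sF-4S+\frac2sS_2-Nzz^T,\qquad N|z|^2\lesssim\frac{\lambda K}{sN}\lesssim g_1.$$
This gives the estimate for $Z^TZ$. The last estimate follows from $\mathcal T^*\mathcal T=Z^THZ+O(\beta\rho_0)$ and (16). ∎

For $A\in\mathcal S$, let $A\otimes A$ denote the operator $A'\mapsto\langle A,A'\rangle A$ on $\mathcal S$. The fourth moment of $X$ is
$$\mathcal M=\sum_i(x_ix_i^T)\otimes(x_ix_i^T)=\Phi^*\Phi+\frac1NF\otimes F.$$
To use its symmetry, associate with each operator $\mathcal A$ on $\mathcal S$ the operator $\mathcal A^\sharp$ on all $d\times d$ matrices given by
$$\langle\mathcal A^\sharp(xy^T),uv^T\rangle=\langle\mathcal A(x\odot u),y\odot v\rangle.$$
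This only permutes tensor indices, so $\|\mathcal A^\sharp\|=\|\mathcal A\|$. From the definition,
$$\begin{aligned}
\mathcal M^\sharp(xy^T)&=\mathcal M(x\odot y),&\mathrm{Id}^\sharp(xy^T)&=\tfrac12(\langle x,y\rangle I+yx^T),\\
(A\otimes A)^\sharp(xy^T)&=Axy^TA,&(\mathcal T\mathcal T^*)^\sharp(xy^T)&=\mathcal T_x\mathcal T_y.
\end{aligned}\tag{18}$$

Let $Y:\mathbb R^d\to\mathcal S$ be linear. The $(b,b')$ entry of $(Y\mathcal T^*)^\sharp I$ is $\sum_{a,c}\mathcal T_{abc}(Ye_c)_{ab'}$. By the symmetry of $\mathcal T$, this matrix is $\mathcal T^*$ applied to a rearrangement of the entries of $Y$. Hence
$$\|(Y\mathcal T^*)^\sharp I\|\le\|\mathcal T\|_{\rm op}\|Y\|,\qquad(\mathcal T\mathcal T^*)^\sharp I=\mathcal T^*\mathcal T.\tag{19}$$

Put $\rho=\lambda/\sqrt\delta$ and $h=\lambda^2/N$. Note that
$$\frac{\rho^2}N\asymp\frac g\delta,\qquad h=\frac{N(\gamma+s)^2}{d^2}=\frac g2+O(\gamma s).\tag{20}$$

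**Lemma 9.** *We have $\sigma\lesssim\delta^{-1/2}$. Consequently $g_1\asymp g$ and $\rho_1\lesssim\rho$. Moreover,*
$$\mathcal M=g\,\mathrm{Id}+h\,I\otimes I+\beta^{-1}\mathcal T\mathcal T^*+\mathcal R,\qquad\|\mathcal R\|\lesssim\rho.\tag{21}$$

*Proof.* Since $N\ge\dim\mathcal S$, polar decomposition gives an isometry $\Omega:\mathcal S\to\mathbb R^N$ with $\Phi=H^{1/2}\Omega$. Put
$$\phi=(gI+Z^TZ)^{1/2},\qquad W=\Omega^*Z\phi^{-1}.$$
Both $Z\phi^{-1}$ and $W$ have operator norm at most $1$. By (16),
$$\Phi^*\Phi=\Omega^*H\Omega=g\,\mathrm{Id}+W\phi^2W^*+O(\rho_0).$$

If $\phi u=\nu u$, then $(H-\nu^2I)Zu=-EZu$. Therefore
$$\|(H^{1/2}-\nu I)Zu\|\le\nu^{-1}\|EZu\|.$$
Summing squares over an orthonormal eigenbasis of $\phi$ gives $\|H^{1/2}Z-Z\phi\|\le\|EZ\phi^{-1}\|\le\|E\|$. It follows that
$$\mathcal T=\Omega^*H^{1/2}Z+O(\rho_0)=W\phi^2+O(\rho_0)=\beta W+O(\rho_1).$$
In particular $W\phi^2W^*=W\mathcal T^*+O(\rho_0)$. Writing $Y=W-\mathcal T/\beta$, we obtain
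$$\mathcal M=g\,\mathrm{Id}+\frac1NF\otimes F+\beta^{-1}\mathcal T\mathcal T^*+Y\mathcal T^*+O(\rho_0),\qquad\|Y\|\lesssim\frac{\rho_1}\beta.\tag{22}$$

Apply $\sharp$ to (22) and evaluate at $I$. By (18) and (19),
$$(\gamma+s)F-2S=\frac{g(d+1)}2I+\frac{F^2}N+\beta^{-1}\mathcal T^*\mathcal T+O(\rho_1+\sqrt d\,\rho_0).$$
Taking traceless parts and using Lemmas 7 and 8 gives
$$\gamma\sigma\lambda\lesssim\sigma\lambda+\sqrt d\,\rho_0\lesssim\sigma\lambda+(1+\sigma)\gamma\lambda/\sqrt\delta.$$
Since $\gamma$ and $\delta$ are large, $\sigma\lesssim\delta^{-1/2}$.

Now (21) follows from (22), because $\|F\otimes F/N-h\,I\otimes I\|\lesssim\lambda\sqrt d\,\|F_0\|/N\lesssim\rho$. ∎

**Proof of Proposition 5(a).** Since $\operatorname{rank}H\le\binom{d+1}2$, the vectors in $\ker H$ orthogonal to $\mathbf 1$ and $\xi$ form a space of dimension at least $N-\binom{d+1}2-2$. By (16), every such vector $f$ satisfies
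$$\frac2sf^TDGDf\ge g\|f\|^2.$$
So $\frac2sS_2$ has at least $N-\binom{d+1}2-2$ eigenvalues that are at least $g$. By Lemmas 8 and 9, it is the sum of a matrix of operator norm at most $g/2$ and a matrix of Hilbert–Schmidt norm $O(g)$. It therefore has only $O(1)$ such eigenvalues. ∎

## 6. Almost commuting projections

**Lemma 10.** *There is a subset $X'\subset X$ with $|X'|\ge N/2$ such that every $x\in X'$ satisfies*
$$\big\|\beta^{-1}\mathcal T_x^2-\sqrt{2s}\,\mathcal T_x-2shI\big\|^2\lesssim\frac{g\beta}\delta+g^2s^2.$$

*Proof.* Let $\mathbf e_i$ be the standard basis of $\mathbb R^N$. Put
$$A_i=\Phi^*\mathbf e_i=x_ix_i^T-F/N,\qquad\Sigma=\frac1N\sum_j\mathcal T_{x_j}^2.$$
We compute $\mathcal MA_i$ in two ways. First, $\mathcal MA_i=\mathcal M^\sharp A_i$ and $\operatorname{tr}A_i=-2\xi_i$, so (18) and (21) give
$$\mathcal MA_i=-g\xi_iI+(g/2+h)A_i+\beta^{-1}(\mathcal T_{x_i}^2-\Sigma)+\mathcal R^\sharp A_i.$$
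Second, $\mathcal MA_i=\Phi^*H\mathbf e_i+(\Phi F)_iF/N$, so (16) gives
$$\mathcal MA_i=gA_i+\Phi^*ZZ^T\mathbf e_i-\Phi^*E\mathbf e_i+\big((\Phi F_0)_i-2\lambda\xi_i\big)F/N.$$

We have $Z^T\mathbf e_i=\tau_ix_i+z$. Comparing the two expressions shows that the matrix in the statement, for $x=x_i$, equals $U_i+U_i'+U_i''$, where
$$\begin{aligned}
U_i&=(\Phi^*Z-\mathcal T)Z^T\mathbf e_i-\Phi^*E\mathbf e_i-\mathcal R^\sharp\Phi^*\mathbf e_i+(\Phi F_0)_iF/N,\\
U_i'&=\xi_i\big(gI-2\lambda F/N-\sqrt{2/s}\,\mathcal T_{x_i}\big),\\
U_i''&=(g/2-h)A_i+\mathcal T_z+\beta^{-1}\Sigma-2shI.
\end{aligned}$$

*The term $U_i$.* Lemmas 8 and 9, together with $\|F\|\lesssim N$, give $\sum_i\|U_i\|^2\lesssim\beta\rho^2$. By (20), $\|U_i\|^2\lesssim g\beta/\delta$ for all but at most $N/6$ indices.

*The term $U_i'$.* By (13),
$$\|\xi^2-2t\xi\|\lesssim\frac g{\sqrt N}+\frac{\sqrt\beta\,\rho+\lambda\sqrt g}N\lesssim1.$$
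So $|\xi_i||\xi_i-2t|\lesssim1/d$ for all but at most $N/6$ indices. The number of indices with $|\xi_i|>s$ is at most $\|\xi\|^2/s^2\lesssim N/\delta$, hence at most $N/6$.

Since $t\ge s$, all other indices satisfy $|\xi_i|\lesssim1/(ds)$. For them,
$$\|U_i'\|^2\lesssim\frac{g^2d+\beta^2\gamma/s}{d\delta}\lesssim\frac{g\beta}\delta.$$

*The term $U_i''$.* By (20), $\|(g/2-h)A_i\|\lesssim gs$. Also $\|\mathcal T_z\|\lesssim\lambda|z|\lesssim g/\sqrt\delta$. By the symmetry of $\mathcal T$, (19) and Lemma 8,
$$\Sigma=\frac1N\sum_a\lambda_a\mathcal T_{e_a}^2=\frac\lambda N\mathcal T^*\mathcal T+\frac1N(\mathcal TF_0\mathcal T^*)^\sharp I=2sh\beta I+O(\beta g/\sqrt\delta).$$
Thus $\|U_i''\|^2\lesssim g^2s^2+g^2/\delta$ for every $i$. Since $g\le\beta$, the lemma follows. ∎

Define
$$\Delta=\frac{2\lambda}{\beta+4h},\qquad\eta=\frac{d^{1/2}}{\delta^{3/2}}+\frac d{\delta^{5/2}}+\frac{\gamma^{1/2}}{d^{1/4}\delta^{3/4}}.$$

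**Lemma 11.** $\operatorname{dist}(2\Delta,\mathbb Z)\lesssim\eta$.

*Proof.* We may assume $\eta\le1$.

*Step 1: projections.* Let $r_-<r_+$ be the roots of $r^2-\sqrt{2s}\,\beta r-2sh\beta$. Put
$$\Gamma=r_+-r_-,\qquad L_x=(\mathcal T_x-r_-I)/\Gamma.$$
Then $\Gamma^2=2s\beta(\beta+4h)\asymp s\beta^2$. For $x\in X'$, Lemma 10 and $s\beta\asymp\gamma\delta$ give
$$\|L_x^2-L_x\|^2\lesssim\varepsilon:=\frac\beta{\delta^3}+\frac{gs^2}{\delta^2}.$$
We record that
$$\varepsilon\lesssim\frac d{\delta^{5/2}}+\frac1\delta\le\eta,\qquad\frac\varepsilon{\gamma s}\asymp\frac d{\delta^3}+\frac\gamma{d^{1/2}\delta^{3/2}}\le\eta^2.\tag{23}$$
Let $P_x$ be the spectral projection of $L_x$ for the interval $[1/2,\infty)$, and put $D_x=L_x-P_x$. Then $\|D_x\|^2\le4\|L_x^2-L_x\|^2\lesssim\varepsilon$.

For $x,y\in X'$, let $\nu_j\in[0,1]$ be the eigenvalues of $P_xP_yP_x$. Then
$$\langle P_x,P_y\rangle=\sum_j\nu_j,\qquad\|[P_x,P_y]\|^2=2\sum_j\nu_j(1-\nu_j).$$
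Since $\min(\nu,1-\nu)\le2\nu(1-\nu)$, we obtain
$$\operatorname{dist}(\langle P_x,P_y\rangle,\mathbb Z)\le\|[P_x,P_y]\|^2\lesssim\|[L_x,L_y]\|^2+\eta.\tag{24}$$

*Step 2: a random quadruple.* Choose $x,x',y,y'$ independently and uniformly from $X'$. Put $u=x-x'$, $v=y-y'$ and $p=\gamma^2/d$. By Lemma 6,
$$\|\mathbb E\,xx^T\|_{\rm op},\ \|\mathbb E\,uu^T\|_{\rm op}\lesssim\gamma/d.\tag{25}$$

Since $\mathbb E|u|^2\ge\gamma$, we have $\mathbb E\langle u,v\rangle^2=\|\mathbb E\,uu^T\|^2\ge p$. Outcomes in which $\{x,x'\}$ meets $\{y,y'\}$ contribute only $O(\gamma^2/N)$ to this expectation. In all other outcomes, (3) shows that $\langle u,v\rangle$ is a sum of four numbers $\pm1$. Hence
$$\Pr\big(|\langle u,v\rangle|\in\{2,4\}\big)\gtrsim p.\tag{26}$$

*Step 3: commutators.* The matrix $\mathcal M^\sharp(xy^T)$ is symmetric. So (18) and (21) give
$$\beta^{-1}[\mathcal T_x,\mathcal T_y]=(g/2-h)(xy^T-yx^T)+O\big(\|\mathcal R^\sharp(xy^T)\|\big).$$
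By (20) and (25),
$$\mathbb E\|[L_x,L_y]\|^2\lesssim\frac{g^2s^2+\rho^2\gamma^2/d^2}{(\gamma\delta)^2}\lesssim p\Big(\frac1\delta+\frac d{\delta^3}\Big)\lesssim p\eta.\tag{27}$$

*Step 4: traces.* Write $\mathcal T^*\mathcal T=2s\lambda\beta I+V$, where $\|V\|\lesssim\beta\rho$. We have $2s\lambda\beta/\Gamma^2=\Delta/2$ and $P_x-P_{x'}=\mathcal T_u/\Gamma-(D_x-D_{x'})$. Therefore
$$\langle P_x-P_{x'},P_y-P_{y'}\rangle=\frac\Delta2\langle u,v\rangle+\Theta_1-\Theta_2-\Theta_3+O(\varepsilon),\tag{28}$$
where
$$\Theta_1=\frac{\langle Vu,v\rangle}{\Gamma^2},\qquad\Theta_2=\frac{\langle\mathcal T^*(D_x-D_{x'}),v\rangle}\Gamma,\qquad\Theta_3=\frac{\langle\mathcal T^*(D_y-D_{y'}),u\rangle}\Gamma.$$
By independence, (23) and (25),
$$\mathbb E\Theta_1^2\lesssim\frac{\beta^2\rho^2}{\Gamma^4}\cdot\frac{\gamma^2}{d^2}\asymp p\,\frac d{\delta^3}\le p\eta^2,$$
$$\mathbb E\Theta_2^2=\mathbb E\Theta_3^2\lesssim\frac{\beta^2\varepsilon}{\Gamma^2}\cdot\frac\gamma d\asymp p\,\frac\varepsilon{\gamma s}\lesssim p\eta^2.$$

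*Step 5: conclusion.* By these bounds and (27), the nonnegative random variable
$$\eta^{-2}(\Theta_1^2+\Theta_2^2+\Theta_3^2)+\eta^{-1}\sum_{\tilde x\in\{x,x'\}}\ \sum_{\tilde y\in\{y,y'\}}\|[L_{\tilde x},L_{\tilde y}]\|^2$$
has mean $O(p)$. By (26), it is $O(1)$ for some outcome with $|\langle u,v\rangle|\in\{2,4\}$.

For this outcome, (24) shows that the left side of (28) is within $O(\eta)$ of an integer. Hence $\Delta$ or $2\Delta$ is within $O(\eta)$ of an integer. In both cases $2\Delta$ is. ∎

**Proof of Proposition 5(b).** By the definition of $\Delta$,
$$\frac1\Delta=s+\frac g{2\lambda}+\frac{2\lambda}N=s+\frac{3\gamma}d+O(1/d).$$
So $\Delta\asymp\sqrt{d/\delta}$, and (14) gives $1/\Delta\le1+O(d^{-1/2})$. Substituting for $s$ in (14) yields
$$\frac d{\Delta^2}-\frac{4\gamma}\Delta=d-\gamma^2+O(1).\tag{29}$$

Let $m$ be an integer nearest to $2\Delta$. Then $m\ge2$ and $m\asymp\Delta$. Since $\gamma\Delta\lesssim d$, Lemma 11 shows that replacing $\Delta$ by $m/2$ changes the left side of (29) by
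$$O\Big(\frac{d\eta}{\Delta^3}\Big)=O\Big(1+\frac{\sqrt d}\delta+\frac{\sqrt\gamma}{m^{3/2}}\Big).$$
Rearranging gives the stated inequality.

If $m=2$, then $\delta\asymp d$ and the inequality reads $(\gamma-2)^2\lesssim\sqrt\gamma$. This is false for $\gamma\ge C_0$. So $m\ge3$. ∎

## 7. Proofs of Theorems 1 and 2

By taking $C$ large and $\gamma=1$, we include any bounded range of $d$ among the exceptions. So let $d$ be large, and let $X\subset\mathbb R^d$ be a two-distance set with at least $\binom{d+1}2$ points that is not similar to $J(d+1,2)$.

By [9], we may scale $X$ so that its squared distances are $2\gamma\pm2$, where $\gamma=2\kappa-1\le\sqrt{2d}$ is odd. By [4], $\kappa\ne2$. Theorem 3 excludes the finitely many $\kappa\ge3$ with $\gamma<C_0$, since for them $M_\kappa(d)\le(1+o(1))d^2/6$. Hence Proposition 5 applies.

If $|d-\gamma^2|>C_0$, then $\delta>C_0$, and part (a) gives $|X|\le\binom{d+1}2+O(1)$. This proves Theorem 2.

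For Theorem 1, suppose that condition 1 fails for this $\gamma$. Then $\delta\ge\max(C_0,\gamma^{4/5})$. Let $m\ge3$ be given by part (b). Since $1-4/m^2\ge5/9$, we get $d\lesssim\gamma^2+\sqrt d$, so $d\asymp\gamma^2$. Therefore
$$m\lesssim\gamma^{3/5},\qquad\sqrt d/\delta\lesssim\gamma^{1/5}.$$
Dividing the inequality in (b) by $1-4/m^2$ gives condition 2. Thus $d\in\mathcal E$.

It remains to count $\mathcal E$. For a given $\gamma$, the number of $d$ satisfying condition 1 or 2 is
$$\lesssim\gamma^{4/5}+\sum_{3\le m\le C\gamma^{3/5}}\Big(\gamma^{1/5}+\frac{\gamma^{1/2}}m\Big)\lesssim\gamma^{4/5}.$$
Only values $\gamma\lesssim\sqrt x$ contribute dimensions $d\le x$. Hence $|\mathcal E\cap[1,x]|\lesssim x^{9/10}$. ∎
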